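\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\frF}{\mathfrak F}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ctr}{\mathrm{ctr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{The Stable Rank of Tensor Products of\\ Simple Exact $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ and $B$ be simple, separable, unital, exact $C^*$-algebras of infinite dimension, and suppose that $A$ has stable rank one. We show that $A\otimes B$ has stable rank one when $B$ has a trace, and that it has strict comparison even if both factors fail to have it. No nuclearity is assumed, and the trace simplices are arbitrary. In particular, $C^*_{\red}(G)\otimes A$ has stable rank one for every exact $C^*$-simple group $G$. The main step is to find reduced amalgamated free products inside the uniform tracial ultrapower of $A$.
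\end{abstract}

\section*{Introduction}

Which constructions of finite, simple $C^*$-algebras force stable rank one, i.e.\ density of the invertible elements \cite{Rf}? Villadsen's examples \cite{Vi2} show that finiteness and simplicity alone do not. Two constructions have received particular attention: free products and tensor products.

Dykema, Haagerup and R\o rdam proved in \cite{DHR} that tracial reduced free products satisfying the Avitzour condition have stable rank one. Strict comparison for algebras such as $C^*_{\red}(F_2)$ was obtained much later, in \cite{AGKP}, by way of Robert's notion of selflessness.

For tensor products (always minimal in this paper), Kirchberg showed that the product of two simple, non-elementary $C^*$-algebras is purely infinite unless both are stably finite (see \cite[Theorem 4.1.10]{R3}). In the finite case, R\o rdam obtained stable rank one when one factor is a UHF algebra \cite{R1} or the Jiang--Su algebra \cite{R4}. Fu has recently proved in \cite{Fu2} that it suffices for one factor to be separable, \emph{nuclear} and of stable rank one. These proofs use approximately central matrix algebras, or cones over them, and algebras such as $C^*_{\red}(F_2)$ have none that are large in trace. Without nuclearity, Ozawa has shown in \cite{Oz} that selflessness survives tensoring with a simple exact algebra that has a unique trace. There, one factor has strict comparison from the outset.

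Our main result, Theorem \ref{thm-main}, treats exact algebras in general. Let $A$ and $B$ be simple, unital and infinite dimensional, with $B$ exact. Suppose that $A$ is separable, has stable rank one, and that its quasitraces are traces (which holds if $A$ is exact). Then $A\otimes B$ has strict comparison. It has stable rank one if $B$ has a trace, and is purely infinite otherwise. Note that $A$ may fail strict comparison \cite{Vi1} and that $B$ may have any stable rank.

It follows that the simple, separable, unital, exact $C^*$-algebras of stable rank one form a class that is closed under tensor products. It also follows that the free products of \cite{DHR}, when they are separable and exact, keep stable rank one after tensoring with any simple, unital, exact algebra with a trace.

The problem closest to \cite{DHR} is whether $C^*_{\red}(G)$ has stable rank one whenever it is simple (cf.\ \cite[Problem XCI]{STW}). We do not solve it. For exact groups we obtain that $C^*_{\red}(G)\otimes A$ has stable rank one for every $A$ as above (Corollary \ref{cor-groups}), so the case that remains is the one where $A$ is a matrix algebra.

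The proof replaces central sequences by free ones. Popa showed in \cite{Po} that the ultrapower of a separable II$_1$ factor contains unitaries that are free from the factor. We prove a version of this that holds for all traces of $A$ at once, with amalgamation over an abelian subalgebra (Theorem \ref{thm-free}). A free product estimate of the kind used in \cite{Ha} and \cite{DR} then gives comparison in $A\otimes B$ up to an error $r\otimes 1$ of small rank. We remove this error by an idea from \cite{Fu2}: stable rank one makes the error very divisible, and the second tensor factor absorbs what is left. Freeness relative to a family of traces is also studied in \cite{FHMS}, in a form which forces the trace simplex to be Bauer.

Section \ref{sec-special} presents the argument in a case where Popa's theorem can be quoted. Section \ref{sec-prelim} collects notation and known facts. Sections \ref{sec-proj} and \ref{sec-free} concern the ultrapower of $A$, and the main theorem is proved in Section \ref{sec-main}. Section \ref{sec-other} discusses the hypotheses.

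\section{A special case}
\label{sec-special}

We write $a\precsim b$ for Cuntz subequivalence of positive elements and $[a]$ for the Cuntz class of $a$. The rank of $a$ with respect to a trace $\tau$ is $d_\tau(a)=\lim_n\tau(a^{1/n})$. The following proposition is not needed later, but its proof is a small model of the general one.

\begin{proposition}
Let $A$ and $B$ be simple, separable, unital, exact and infinite dimensional, with unique tracial states $\tau$ and $\sigma$. Suppose that $B$ contains the CAR algebra unitally. If $p,q\in A\otimes B$ are projections with $(\tau\otimes\sigma)(p)<(\tau\otimes\sigma)(q)$, then $p\precsim q\oplus(s\otimes 1)$ for every non-zero $s\in A_+$.
\end{proposition}

\begin{proof}
Put $p_0=(\tau\otimes\id)(p)$ and $q_0=(\tau\otimes\id)(q)$. The algebra $B$ has the Dixmier property \cite{HZ}. Taking products of unitaries that average $q_0$ with unitaries that average $p_0$, and rescaling, we find $z_1,\dots,z_m\in B$ with
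\[
\sum_k z_k^*q_0z_k\ge 1,\qquad \Big\|\sum_k z_kp_0z_k^*\Big\|<1 .
\]
The tracial ultrapower $\cM=\ell^\infty(A)/J$ is the ultrapower of a II$_1$ factor, so by \cite{Po} it contains a semicircular system $s_1,\dots,s_m$ that is free from $A$. In a faithful representation of $C^*(A,s_1,\dots,s_m)$ we may write $s_k=l_k+l_k^*$, where $l_j^*al_k=\delta_{jk}\tau(a)$ for $a\in A$. Then $x=\sum s_k\otimes z_k$ is the sum of $L=\sum l_k\otimes z_k$ and $R=\sum l_k^*\otimes z_k$, and we have $L^*qL\ge1$ and $\|Rp\|<1$. Hence $qx$ is bounded below on the range of $p$, and $p\precsim q$ in $\cM\otimes B$.

Since $B$ is exact, the kernel of $\ell^\infty(A)\otimes B\to\cM\otimes B$ is $J\otimes B$. Lifting, and evaluating at a suitable coordinate, we get $p\precsim q\oplus((r-\e)_+\otimes1)$ for some $\e>0$ and some $r\in A_+$ with $d_\tau(r)<d_\tau(s)$. (This step is written out in the proof of Theorem \ref{thm-main}.) By \cite{Ha}, $\tau$ is the only normalized quasitrace on $A$, so $2^n[(r-\e)_+]\le 2^n[s]$ for large $n$. As $1_B$ is a sum of $2^n$ equivalent projections, it follows that $(r-\e)_+\otimes1\precsim s\otimes1$.
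\end{proof}

\section{Preliminaries}
\label{sec-prelim}

From now on $A$ is a simple, separable, unital, infinite dimensional $C^*$-algebra of stable rank one on which every quasitrace (meaning $2$-quasitrace) is a trace. Since $A$ is stably finite, its tracial state space $T(A)$ is non-empty. Traces are extended to matrices without normalization. For $\delta>0$, let $f_\delta$ be the continuous function that is $0$ on $[0,\delta]$, linear on $[\delta,2\delta]$ and $1$ on $[2\delta,\infty)$.

\subsection{Cuntz comparison}

Let $\Cu(D)$ be the semigroup of Cuntz classes of positive elements in $D\otimes\cK$. We write $x\ll[a]$ if $x\le[(a-\e)_+]$ for some $\e>0$. The following facts are standard; see \cite{R2} and \cite[Section 2]{Fu2}.

\begin{itemize}
\item[(C1)] If $(a-\delta/2)_+\precsim b$, then $f_\delta(a)=w^*w$ for some $w$ in the closed right ideal generated by $b$.
\item[(C2)] If $x'\ll x\le y$, then $x'+z\le y\le x+z$ for some $z$ \cite{RW}.
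\item[(C3)] Let $D$ be simple and unital. If $y\neq0$, if $d_\tau(x)<d_\tau(y)$ for every normalized quasitrace $\tau$, and if $x'\ll x$, then $(k+1)x'\le ky$ for some $k\ge1$.
\item[(C4)] Let $D$ be simple, unital and infinite dimensional. For $x\ne0$ and $n\ge1$ there is $y\ne0$ with $ny\le x$.
\end{itemize}

We also need two deeper facts about the algebra $A$.

\begin{itemize}
\item[(C5)] In $\Cu(A)$, the relation $x+w\ll y+w$ implies $x\le y$ \cite[Theorem 4.3]{RW}. Any two elements have an infimum, and $(x\wedge y)+w=(x+w)\wedge(y+w)$ \cite[Theorem 3.8]{APRT}.
\item[(C6)] Every strictly positive, continuous, affine function on $T(A)$ has the form $\tau\mapsto d_\tau(x)$ for some $x\in\Cu(A)$ \cite[Theorem 8.11]{Th1}.
\end{itemize}

A simple unital algebra $D$ has \emph{strict comparison} (by traces) if $x\le y$ in $\Cu(D)$ whenever $y\ne0$ and $d_\rho(x)<d_\rho(y)$ for all $\rho\in T(D)$. When $T(D)$ is empty, this says that $D$ is purely infinite.

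\subsection{The uniform tracial ultrapower}

Fix a free ultrafilter $\omega$ on $\mathbb N$, and put
\[
J=\Big\{(a_n)\in\ell^\infty(A) : \lim_\omega\sup_{\tau\in T(A)}\tau(a_n^*a_n)=0\Big\},\qquad \cM=\ell^\infty(A)/J .
\]
We regard $A$ as a subalgebra of $\cM$. Every element of $A$ is a limit of products of a unitary and a positive element. The same is therefore true in $\cM$, so $\cM$ has stable rank one. Let $\cT$ be the set of traces on $\cM$ of the form $(a_n)\mapsto\lim_\omega\tau_n(a_n)$ with $\tau_n\in T(A)$. No non-zero positive element vanishes on all of $\cT$, and hence
\begin{equation}
\label{eq-norm}
\|x\|=\sup_{\tau\in\cT}\ \lim_{k\to\infty}\tau\big((x^*x)^k\big)^{1/2k},\qquad x\in\cM .
\end{equation}

By a \emph{condition} on a finite tuple $x$ from $\cM$ we mean a requirement of the form
\[
\sup_{\tau\in\cT}\Phi\big(\tau(P_1(x)),\dots,\tau(P_r(x))\big)\le0,
\]
where $\Phi$ is a continuous real function and the $P_i$ are $^*$-polynomials with coefficients in $\cM$. An equation $P(x)=0$ is such a condition. The left-hand side is the limit along $\omega$ of the corresponding suprema over $T(A)$, evaluated on lifts. Kirchberg's $\e$-test \cite[Lemma 3.1]{KR} therefore gives the following principle, which we call \emph{saturation}. Given countably many conditions, if each finite number of them can be met up to an arbitrarily small error by a tuple of contractions, then some tuple of contractions meets all of them exactly.

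\subsection{Reduced amalgamated free products}
\label{subsec-free}

Let $Q$ be a unital abelian subalgebra of a unital $C^*$-algebra $N$, and let $E\colon N\to Q$ be a faithful conditional expectation. Given a probability measure $\mu$ on the circle and $m\ge1$, let $(\frF_m(\mu),\tilde E)$ be the reduced free product, amalgamated over $Q$, of $(N,E)$ and $m$ copies of $(Q\otimes C(\operatorname{supp}\mu),\id\otimes\mu)$; see \cite[Section 4.7]{BO}. It is generated by $N$ and unitaries $\tilde u_1,\dots,\tilde u_m$ that commute with $Q$.

\begin{lemma}
\label{lemma-fock}
Suppose that $\int z\,d\mu(z)=\kappa$, where $\kappa=\exp(-1/2)$. Let $B$ be a unital $C^*$-algebra, and let $a,b,e\in N\otimes B$ be positive contractions with $ae=e$. Put $\hat E=E\otimes\id$. Suppose that $z_1,\dots,z_m\in Q\otimes B$ satisfy
\[
\|z_k\|\le\theta,\qquad \sum_kz_k^*\hat E(b)z_k\ge1,\qquad \sum_kz_k\hat E(a)z_k^*\le\gamma,
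\]
where $\sqrt\gamma+4\theta<1$. Then $e\precsim b$ in $\frF_m(\mu)\otimes B$.
\end{lemma}

\begin{proof}
The element $x_k=(1-\kappa^2)^{-1/2}(\tilde u_k-\kappa)$ is normal, has mean $0$ and variance $1$, and has norm at most $3$. Represent $\frF_m(\mu)$ on the free product Hilbert $Q$-module. Let $P_k$ be the projection onto the words whose first letter comes from the factor containing $\tilde u_k$. These projections are mutually orthogonal and commute with $Q$. Moreover, $P_jyP_k=\delta_{jk}E(y)P_k$ for $y\in N$, and $P_k^\perp cP_k^\perp=\mu(c)P_k^\perp$ for $c\in C^*(\tilde u_k)$. It follows that $x_k=L_k+R_k+D_k$, where
\[
L_k=P_kx_kP_k^\perp,\qquad R_k=P_k^\perp x_kP_k,\qquad D_k=P_kx_kP_k
\]
all commute with $Q$, and that
\[
L_j^*yL_k=R_jyR_k^*=\delta_{jk}E(y)P_k^\perp,\qquad y\in N .
\]
Put $x=\sum_kx_kz_k$, and write $x=L+R+D$ accordingly. Then $\|D\|\le3\theta$, and
\[
L^*bL=\sum_kz_k^*\hat E(b)z_kP_k^\perp\ge1-\theta^2,\qquad
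RaR^*=\sum_kz_k\hat E(a)z_k^*P_k^\perp\le\gamma .
\]
Since $e=a^{1/2}e$, every vector $\xi$ in a faithful representation satisfies
\[
\|b^{1/2}xe\xi\|\ge\big(\sqrt{1-\theta^2}-\sqrt\gamma-3\theta\big)\|e\xi\|\ge(1-\sqrt\gamma-4\theta)\|e\xi\| .
\]
Thus $ex^*bxe$ dominates a positive multiple of $e^2$.
\end{proof}

\section{Projections in the ultrapower}
\label{sec-proj}

Although $A$ may fail strict comparison, the failure can be confined to a very divisible error. Our first lemma makes this precise; compare \cite[Section 3]{Fu2}.

\begin{lemma}
\label{lemma-error}
Let $x'\ll x$ and $y$ be elements of $\Cu(A)$ with $d_\tau(x)<d_\tau(y)$ for all $\tau\in T(A)$. Then there is an integer $C$ such that for every $L\ge1$ there exists $z\in\Cu(A)$ with
\[
x'\le y+z,\qquad Lz\le C[1].
\]
\end{lemma}

\begin{proof}
Choose $x'\ll x''\ll x$. By (C3) we have $kx''\le ky$ for some $k$. Choose $m$ such that $x''\le u$, where $u=m[1]$. By (C2) there is $w$ with $x'+w\le u\le x''+w$. Then $ku\le k(y+w)$.

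Put $c=u\wedge(y+w)$. We may assume that $L>k$. By (C5),
\[
Lc=\bigwedge_{j=0}^L\big(ju+(L-j)(y+w)\big)\ge(L-k)u .
\]
As $u\ll u$, there is $c'\ll c$ with $(L-k)u\le Lc'$. By (C2) there is $z$ with $c'+z\le u\le c+z$. Now
\[
Lz+(L-k)u\le Lu\ll ku+(L-k)u,\qquad x'+w\le u\ll y+z+w .
\]
Cancelling by (C5), we get $Lz\le km[1]$ and $x'\le y+z$.
\end{proof}

\begin{lemma}
\label{lemma-approx}
Let $a,b\in(A\otimes\cK)_+$ and $\e,\delta>0$. Suppose that $d_\tau(a)<d_\tau(b)+\e$ for all $\tau\in T(A)$. Then there is $x$ in the closed right ideal generated by $b$ such that $x^*x\le f_\delta(a)$ and $\tau(f_\delta(a)-x^*x)\le2\e$ for all $\tau\in T(A)$.
\end{lemma}

\begin{proof}
By (C6) there is a class $h$ of constant rank $\e$. Lemma \ref{lemma-error}, with $y=[b]+h$ and $L$ large, gives $(a-\delta/2)_+\precsim b\oplus c$ for some $c$ with $d_\tau(c)\le2\e$ for all $\tau$. By (C1) we have $f_\delta(a)=x^*x+x_1^*x_1$, where $x$ and $x_1$ lie in the closed right ideals generated by $b$ and $c$, respectively. Finally, $\tau(x_1^*x_1)=\tau(x_1x_1^*)\le d_\tau(c)$.
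\end{proof}

\begin{lemma}
\label{lemma-comp}
\begin{itemize}
\item[(i)] Let $a,b,e,g\in M_k(\cM)$ be positive contractions with $ae=e$ and $gb=b$. Suppose that $\tau(a)\le\tau(b)$ for all $\tau\in\cT$. Then $e=x^*x$ for some $x\in M_k(\cM)$ with $gx=x$.
\item[(ii)] For every positive contraction $g\in\cM$ there is a projection $p\in\cM$ with $\tau(p)=\tau(g)$ for all $\tau\in\cT$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Lift $a$ and $b$ to sequences of positive contractions $a_n$ and $b_n$, and let $0<\e<1$. For $\omega$-almost all $n$ we have $\tau(a_n)<\tau(b_n)+\e$ for all $\tau\in T(A)$, and therefore
\[
d_\tau\big((a_n-1+\e)_+\big)\le\tau(a_n)+k\e<d_\tau\big((b_n-\e)_+\big)+(2k+1)\e .
\]
Apply Lemma \ref{lemma-approx} with $\delta=\e/2$ in each such coordinate, and put $a'=f_{\e/2}((a-1+\e)_+)$. We obtain $x\in M_k(\cM)$ with
\[
f_{\e/2}(b)x=x,\qquad x^*x\le a',\qquad \tau(a'-x^*x)\le(4k+2)\e\quad(\tau\in\cT).
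\]
Here $gx=x$ and $a'e=e$. So $xe^{1/2}$ meets the requirements up to an error that tends to $0$ with $\e$, and saturation applies.

(ii) Lift $g$ to positive contractions $g_n$, and let $\e>0$. Fix $n$. By (C6) there is $a\in(A\otimes\cK)_+$ with $d_\tau(a)=\tau(g_n)+\e$ for all $\tau\in T(A)$. By compactness of $T(A)$ there is $\delta>0$ with $\tau(f_\delta(a)^2)>\tau(g_n)$ for all $\tau$. Lemma \ref{lemma-approx}, with $b=1_A$ and with $2\e$ in place of $\e$, gives $x$ such that $e_n=xx^*$ belongs to $A$ and
\[
\tau(g_n)-8\e\le\tau(f_\delta(a)^2)-2\tau(f_\delta(a)-x^*x)\le\tau(e_n^2)\le\tau(e_n)\le\tau(g_n)+\e .
\]
Thus $(e_n)$ is an approximate solution, and saturation applies again.
\end{proof}

Part (i) of the next proposition is due to Fu \cite{Fu1}, and closely related unperforation results appear in \cite{Fu2}. We include the proofs, which are short at this point.

\begin{proposition}
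\label{prop-M}
\begin{itemize}
\item[(i)] $\cM$ has real rank zero.
\item[(ii)] Projections $p,q$ in matrix algebras over $\cM$ satisfy $p\precsim q$ if $\tau(p)\le\tau(q)$ for all $\tau\in\cT$. They are equivalent if equality holds for all $\tau$.
\item[(iii)] For each $m\ge1$, every projection in $\cM$ is a sum of $m$ equivalent projections.
\end{itemize}
\end{proposition}

\begin{proof}
Part (ii) follows from Lemma \ref{lemma-comp} (i) and the faithfulness of the family $\cT$. Part (iii) follows from (ii) and Lemma \ref{lemma-comp} (ii), applied to $p/m$.

For (i), let $h=h^*\in\cM$ and $\e>0$. Choose continuous functions $g_0,g_1,g_2$ with values in $[0,1]$ such that $g_0=1$ on $[\e,\infty)$, $g_1g_0=g_0$, $g_2g_1=g_1$, and $g_2=0$ on $(-\infty,-\e]$. Let $q$ be a projection with the same traces as $g_1(h)$. By Lemma \ref{lemma-comp} (i) we may replace $q$ by an equivalent projection with $g_2(h)q=q$. By the same lemma, $g_0(h)=x^*x$ for some $x$ with $qx=x$.

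Both $q$ and $x$ lie in the hereditary subalgebra $D$ generated by $g_2(h)$, which has stable rank one. By \cite[Corollary 8]{Pe} there is a unitary $u\in D+\bC1$ with $uf_{1/4}(x^*x)u^*=f_{1/4}(xx^*)$. The projection $p=u^*qu\in D$ then satisfies $p(h-\e)_+=(h-\e)_+$ and $p(h+\e)_-=0$. So
\[
(h-\e)_+-(h+\e)_-+\e(2p-1)
\]
is an invertible self-adjoint element within $2\e$ of $h$.
\end{proof}

A \emph{partition} of a projection $p$ is a finite family of projections with sum $p$. Real rank zero has the following consequence, which we refer to as \emph{pinching}. Given a finite set $Y\subseteq\cM$ and $\e>0$, there is a partition $(q_i)$ of $p$ such that each $q_iyq_i$, $y\in Y$, lies within $\e$ of $\bC q_i$. For one self-adjoint $y$, this is seen by approximating $pyp$ by an element with finite spectrum. The estimate persists under refinement, so the real and imaginary parts of the elements of $Y$ can be treated one after another.

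Pinching gives no control over the scalars that appear. The next lemma provides such control.

\begin{lemma}
\label{lemma-pave}
Let $p\in\cM$ be a projection, and let $y_1,\dots,y_n\in p\cM p$ be self-adjoint with $\tau(y_l)\le0$ for all $\tau\in\cT$ and all $l$. For every $\e>0$ there is a partition of $p$ whose members $q$ all satisfy $qy_lq\le\e q$ for $l=1,\dots,n$.
\end{lemma}

\begin{proof}
We take $\e$ rational and prove the statement with $4\e$. By pinching, there are a partition $(p_i)$ of $p$ and rational numbers $\lambda_{li}$ with $\|p_iy_lp_i-\lambda_{li}p_i\|\le\e$. Then $\sum_i(\e-\lambda_{li})\tau(p_i)\ge0$ for all $\tau\in\cT$. By Proposition \ref{prop-M} (ii), after clearing denominators,
\begin{equation}
\label{eq-K0}
\sum_i(\e-\lambda_{li})[p_i]\ge0\quad\text{in }K_0(\cM),\qquad l=1,\dots,n .
\end{equation}
The ordered group $K_0(\cM)$ is unperforated by Proposition \ref{prop-M} (ii). It has the Riesz property because $\cM$ has real rank zero and cancellation \cite{Zh}. By the Effros--Handelman--Shen theorem \cite{EHS} it is a direct limit of groups $\bZ^s$ with the usual order. The finitely many inequalities (\ref{eq-K0}) and $[p_i]\ge0$ already hold at some stage. Hence there are non-zero $g_j\in K_0(\cM)^+$ and integers $m_{ij}\ge0$ with
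\[
[p_i]=\sum_jm_{ij}g_j,\qquad \sum_i(\e-\lambda_{li})m_{ij}\ge0\quad\text{for all }j\text{ and }l .
\]
Decompose each $p_i$ accordingly, into $m_{ij}$ projections of class $g_j$ for each $j$. Let $r_j$ be the sum of all the pieces with index $j$. The non-zero $r_j$ form a partition of $p$, and it suffices to partition each of them.

Fix $j$ and put $m=\sum_im_{ij}$. The $m$ pieces of $r_j$ are equivalent, so $r_j\cM r_j=M_m\otimes C$ for a corner $C$ of $\cM$. The diagonal entries of $r_jy_lr_j$ lie within $\e$ of scalars whose average is at most $\e$. Pinch all the matrix entries of all the elements $r_jy_lr_j$. This gives a partition of $1_C$ such that for each non-zero member $e$ there are self-adjoint matrices $Y_l\in M_m$ with
\[
\|(1\otimes e)y_l(1\otimes e)-Y_l\otimes e\|\le\e .
\]
The normalized trace of $Y_l$ satisfies $\tr(Y_l)\le3\e$.

By Proposition \ref{prop-M} (iii), $eCe$ contains $M_m$ unitally. The space $\bC^m\otimes\bC^m$ has the orthonormal basis
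\[
\xi_{st}=m^{-1/2}\sum_{k\in\bZ_m}\exp(2\pi isk/m)\,\delta_k\otimes\delta_{k+t},\qquad s,t\in\bZ_m,
\]
and $\langle(Y\otimes1)\xi_{st},\xi_{st}\rangle=\tr(Y)$ for all $Y\in M_m$. The corresponding minimal projections $q$ of $M_m\otimes M_m$ form a partition of $1\otimes e$, and $qy_lq\le(\tr(Y_l)+\e)q\le4\e q$.
\end{proof}

\section{Free unitaries in the ultrapower}
\label{sec-free}

We first choose the algebra over which to amalgamate.

\begin{lemma}
\label{lemma-Q}
Let $Q_0$ be a finite dimensional abelian unital subalgebra of $\cM$. There are a separable abelian AF algebra $Q$ with $Q_0\subseteq Q\subseteq\cM$ and a faithful conditional expectation $E$ from $N=C^*(A,Q)$ onto $Q$ such that $\tau\circ E=\tau$ on $N$ for all $\tau\in\cT$.
\end{lemma}

\begin{proof}
By pinching, we can choose finite dimensional abelian algebras $Q_0\subseteq Q_1\subseteq\cdots$ and finite sets $F_1\subseteq F_2\subseteq\cdots$, with $F_n\subseteq C^*(A,Q_{n-1})$, such that $\Psi_n(y)$ is within $1/n$ of $Q_n$ for $y\in F_n$. Here $\Psi_n(y)=\sum qyq$, summed over the minimal projections of $Q_n$. Put $Q=\overline{\bigcup Q_n}$. By a diagonal enumeration we can arrange that $\bigcup F_n$ is dense in $N$.

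For $l\ge n$ the contraction $\Psi_l$ fixes $Q_n$, and $\Psi_l\Psi_n=\Psi_l$. Hence $\Psi_l(y)$ converges in norm to an element $E(y)$ of $Q$ for each $y\in N$. The map $E$ is a conditional expectation that preserves all traces. It is faithful because the family $\cT$ is.
\end{proof}

Fix $Q$, $N$ and $E$ as in the lemma. For $y\in\cM$, let $\|y\|_Q$ be the least constant $c$ such that
\[
|\tau(yq)|\le c\,\tau(q)\qquad\text{for all }\tau\in\cT\text{ and all projections }q\in Q .
\]
This is a seminorm, and $\|y\|_Q\le\|y\|$. For $y\in N$ we have $\|y-E(y)\|_Q=0$. The next lemma produces an element that is free up to second order.

\begin{lemma}
\label{lemma-v}
Let $N'\subseteq\cM$ be a separable $C^*$-algebra. There is a self-adjoint unitary $v\in\cM$ that commutes with $Q$ and satisfies
\[
\tau(vy)=0,\qquad |\tau(vyvy')|\le2\|y\|_Q\,\tau(|y'|)
\]
for all $y,y'\in N'$ and all $\tau\in\cT$.
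\end{lemma}

\begin{proof}
We begin with an observation. Given a projection $p\in\cM$, a finite set $Z\subseteq\cM$ and $\eta>0$, there is a self-adjoint unitary $w\in p\cM p$ with $|\tau(wz)|\le\eta$ for all $z\in Z$ and $\tau\in\cT$. Indeed, let $(e_t)$ be a partition of $p$ that pinches $Z$ to within $\eta$. Write $e_t=e_t'+e_t''$ with $e_t'$ equivalent to $e_t''$, and put $w=\sum_t(e_t'-e_t'')$.

By saturation and continuity, it suffices to treat a finite set $Y\subseteq N'$ of contractions and a finite dimensional unital subalgebra $Q'$ of $Q$, up to a small error. Let $\e>0$. For each minimal projection $q$ of $Q'$, apply Lemma \ref{lemma-pave} to the elements
\[
\operatorname{Re}(\zeta qyq)-\|y\|_Q\,q,\qquad y\in Y,\quad\zeta\in\{\pm1,\pm i\}.
\]
We obtain a partition $p_1,\dots,p_r$ of $1$ that refines $Q'$ and satisfies $\|p_iyp_i\|\le2\|y\|_Q+2\e$ for $y\in Y$.

By the observation, we can choose self-adjoint unitaries $w_i\in p_i\cM p_i$ successively such that $|\tau(w_iz)|\le\e/r^2$ for all $\tau\in\cT$ and all $z$ in
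\[
Y\cup\{yw_jy' : y,y'\in Y,\ j<i\}.
\]
Put $v=\sum_iw_i$. Then $v$ commutes with $Q'$, and $|\tau(vy)|\le\e$ for $y\in Y$. In the sum $\tau(vyvy')=\sum_{i,j}\tau(w_iyw_jy')$, each term with $i\ne j$ has modulus at most $\e/r^2$, by the trace property. Hence
\[
|\tau(vyvy')|\le\Big\|\sum_iw_iyw_i\Big\|\,\tau(|y'|)+\e\le2\|y\|_Q\,\tau(|y'|)+3\e . \qedhere
\]
\end{proof}

We pass from second order to all orders by Lindeberg's replacement method.

\begin{theorem}
\label{thm-free}
For every $m\ge1$ there are a probability measure $\mu$ on the circle with $\int z\,d\mu(z)=\exp(-1/2)$ and a $^*$-homomorphism $\frF_m(\mu)\to\cM$ that is the identity on $N$.
\end{theorem}

\begin{proof}
By a \emph{word} of degree $d$ we mean an expression
\[
W(u)=y_0u_{j_1}^{\pm1}y_1\cdots u_{j_d}^{\pm1}y_d
\]
in an $m$-tuple $u$ of unitaries, where $y_0,\dots,y_d$ are contractions in $N$.

Fix $n\ge1$. Choose $v_1,\dots,v_{mn}\in\cM$ successively by Lemma \ref{lemma-v}, taking $N'=C^*(N,v_1,\dots,v_{k-1})$ at the $k$th step. As a model, let $\tilde v_1,\dots,\tilde v_{mn}$ be self-adjoint unitaries of mean zero that commute with $Q$ and are free over $Q$, from each other and from $N$. They live in a reduced amalgamated free product, whose expectation onto $Q$ we also denote by $\tilde E$. If $w_1,w_2,w_3$ belong to $C^*(N,\tilde v_1,\dots,\tilde v_{k-1})$, then freeness gives
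\begin{equation}
\label{eq-model}
\tilde E(w_1\tilde v_kw_2)=0,\qquad \tilde E(w_1\tilde v_kw_2\tilde v_kw_3)=\tilde E\big(w_1\tilde E(w_2)w_3\big).
\end{equation}

Let $u^{(0)}=(1,\dots,1)$. Obtain $u^{(k)}$ from $u^{(k-1)}$ by multiplying the coordinate with index $\lceil k/n\rceil$ on the right by $\exp(in^{-1/2}v_k)$. Define $\tilde u^{(k)}$ in the same way from the $\tilde v_k$. Fix $d$, and put
\[
\Delta_k=\sup\big\{\|W(u^{(k)})-\tilde E(W(\tilde u^{(k)}))\|_Q : W\text{ is a word of degree at most }d\big\}.
\]
Then $\Delta_0=0$. We claim that
\begin{equation}
\label{eq-rec}
\Delta_k\le(1+2d^2n^{-1})\Delta_{k-1}+d^3n^{-3/2}.
\end{equation}

To prove this, let $F(t)$ be the element obtained from $W(u^{(k)})$ by replacing $\exp(in^{-1/2}v_k)$ with $\exp(itv_k)$. Define $\tilde F(t)$ similarly. Then $F(0)=W(u^{(k-1)})$ and $\|F'''(t)\|\le d^3$. The derivative $F'(0)$ is a sum of terms $\pm iw_1v_kw_2$, and $F''(0)$ is a sum of at most $d^2$ terms $\pm w_1v_kw_2v_kw_3$. In each term the $w_i$ are words in $u^{(k-1)}$ of total degree at most $d$. The same statements hold for $\tilde F$, with the same words evaluated at $\tilde u^{(k-1)}$; we denote these by $\tilde w_i$.

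By Lemma \ref{lemma-v} and (\ref{eq-model}), we have $\|F'(0)\|_Q=0$ and $\tilde E(\tilde F'(0))=0$. Consider a term of $F''(0)$, and put $c=\tilde E(\tilde w_2)$. This is a contraction in $Q$, so $v_kcv_k=c$, and $\|w_2-c\|_Q\le\Delta_{k-1}$. For $\tau\in\cT$ and a projection $q\in Q$, Lemma \ref{lemma-v} gives
\[
\big|\tau\big(w_1v_k(w_2-c)v_kw_3q\big)\big|\le2\Delta_{k-1}\tau(|w_3qw_1|)\le2\Delta_{k-1}\tau(q).
\]
Since $w_1cw_3$ is again a word of degree at most $d$, it follows from (\ref{eq-model}) that
\[
\|w_1v_kw_2v_kw_3-\tilde E(\tilde w_1\tilde v_k\tilde w_2\tilde v_k\tilde w_3)\|_Q
\le2\Delta_{k-1}+\|w_1cw_3-\tilde E(\tilde w_1c\tilde w_3)\|_Q\le3\Delta_{k-1}.
\]
Taylor's formula at $t=n^{-1/2}$ now gives (\ref{eq-rec}).

Iterating (\ref{eq-rec}), we get
\begin{equation}
\label{eq-final}
\Delta_{mn}\le md^3\exp(2md^2)\,n^{-1/2}.
\end{equation}
The tuple $\tilde u^{(mn)}$ has the same joint moments with $N$ as the generators of $\frF_m(\mu_n)$, where $\mu_n$ is the common distribution of its coordinates. We have $\int z\,d\mu_n(z)=\cos(n^{-1/2})^n$, which tends to $\exp(-1/2)$. Pass to a subsequence along which $\mu_n$ converges weakly to a measure $\mu$. By freeness, the expectation of a fixed word in the generators of $\frF_m(\mu_n)$ is a fixed polynomial, with coefficients in $Q$, in the moments of $\mu_n$. So it converges in norm to $\tilde E(W(\tilde u))$, where $\tilde u$ is the tuple of generators of $\frF_m(\mu)$.

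By (\ref{eq-final}) and saturation, there is therefore an $m$-tuple $u$ of unitaries in $\cM$ with
\[
\tau(W(u))=\tau\big(\tilde E(W(\tilde u))\big)
\]
for all words $W$ and all $\tau\in\cT$. By (\ref{eq-norm}), $\|P(u)\|\le\|P(\tilde u)\|$ for every linear combination $P$ of words. Hence $P(\tilde u)\mapsto P(u)$ extends to the required $^*$-homomorphism.
\end{proof}

\section{The main theorem}
\label{sec-main}

The next lemma supplies the coefficients needed in Lemma \ref{lemma-fock}. It takes the place of the Dixmier property in Section \ref{sec-special}.

\begin{lemma}
\label{lemma-coeff}
Let $B$ be a simple unital $C^*$-algebra, and let $a,b\in B$ be positive contractions with $b\ne0$ and $\sigma(a)<\sigma(b)$ for all $\sigma\in T(B)$. Then there are $z_1,\dots,z_m\in B$ and $\eta>0$ with
\begin{equation}
\label{eq-coeff}
\sum_kz_k^*bz_k\ge1+\eta,\qquad \sum_kz_kaz_k^*\le1-\eta .
\end{equation}
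\end{lemma}

\begin{proof}
The pairs $(\sum z_k^*bz_k-c,\ \sum z_kaz_k^*+c')$, with $z_k\in B$ and $c,c'\in B_+$, form a convex subset of $B\oplus B$. If (\ref{eq-coeff}) has a solution in $B^{**}$, then by Kaplansky's density theorem $(1+\eta,1-\eta)$ lies in the weak closure of this set, and hence in its norm closure. So it suffices to solve (\ref{eq-coeff}) in $B^{**}$, and we may treat the finite and the properly infinite summand separately.

In the finite summand, with centre-valued trace $\ctr$, compactness of $T(B)$ gives $\ctr(b)\ge\ctr(a)+\delta$ for some $\delta>0$. By Dixmier's approximation theorem there are unitaries $u_1,\dots,u_r$ and $v_1,\dots,v_s$ such that $\frac1r\sum u_i^*bu_i$ is close to $\ctr(b)$ and $\frac1s\sum v_jav_j^*$ is close to $\ctr(a)$. Put $z_{ij}=(rs\,\ctr(b))^{-1/2}u_iv_j$. The two sums in (\ref{eq-coeff}) are then as close as we like to $1$ and to $\ctr(a)\ctr(b)^{-1}\le1-\delta$, respectively. It remains to rescale.

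In the properly infinite summand, choose $y_i\in B$ with $\sum y_i^*by_i=2$, and choose isometries $s_1,\dots,s_n$ with orthogonal ranges. Put $z_{ij}=n^{-1/2}y_is_j$. The first sum equals $2$, and the second is at most $n^{-1}\sum y_iy_i^*$, which is small for large $n$.
\end{proof}

\begin{lemma}
\label{lemma-quot}
Let $B$ be a simple unital $C^*$-algebra, and let $a,b,e\in A\otimes B$ be positive contractions with $b\ne0$ and $ae=e$. Suppose that $(\tau\otimes\sigma)(a)<(\tau\otimes\sigma)(b)$ for all $\tau\in T(A)$ and $\sigma\in T(B)$. Then $e\precsim b$ in $\cM\otimes B$.
\end{lemma}

\begin{proof}
Choose a state $\varphi$ on $B$ with $(\id\otimes\varphi)(b)\ne0$. The set
\[
Y=\{(\id\otimes\sigma)(a-b) : \sigma\in T(B)\}\cup\{-(\id\otimes\varphi)(b)\}
\]
is a norm compact set of self-adjoint elements of $A$, and every tracial state is strictly negative on it. So there is $\delta>0$ with $\tau(y)\le-3\delta$ for all $y\in Y$ and $\tau\in\cT$. Apply Lemma \ref{lemma-pave}, with $p=1$ and $\e=\delta$, to the elements $y+3\delta$, where $y$ runs through a finite $\delta$-net in $Y$. We get a partition of $1$ whose members satisfy $qyq\le-\delta q$ for all $y\in Y$. Let $Q_0$ be its linear span, and let $Q$, $N$ and $E$ be as in Lemma \ref{lemma-Q}. Then $E(y)\le-\delta$ for all $y\in Y$.

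Write $Q=C(\Omega)$, so that $\hat E=E\otimes\id$ takes values in $C(\Omega,B)$. By the choice of $Y$, the elements $\hat E(a)(t)$ and $\hat E(b)(t)$ satisfy the hypotheses of Lemma \ref{lemma-coeff} for each $t\in\Omega$. A solution of (\ref{eq-coeff}) at $t$ works, with a smaller $\eta$, on a neighbourhood of $t$. As $\Omega$ is compact and totally disconnected, we can patch finitely many solutions over a clopen partition. This gives $z_1,\dots,z_m\in Q\otimes B$ and $\gamma<1$ with
\[
\sum_kz_k^*\hat E(b)z_k\ge1,\qquad \sum_kz_k\hat E(a)z_k^*\le\gamma .
\]
Replacing each $z_k$ by $r$ copies of $r^{-1/2}z_k$, with $r$ large, we may assume that $\sqrt\gamma+4\max_k\|z_k\|<1$. Let $\mu$ be given by Theorem \ref{thm-free}. By Lemma \ref{lemma-fock} we have $e\precsim b$ in $\frF_m(\mu)\otimes B$, and hence in $\cM\otimes B$.
\end{proof}

The last lemma disposes of the error that arises when we lift from $\cM$ to $A$. It is an instance of the comparison of elementary tensors found in \cite{Fu2}.

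\begin{lemma}
\label{lemma-small}
Let $B$ be simple, unital and infinite dimensional, and let $0\ne h\in\Cu(A\otimes B)$. There is $\delta>0$ such that $[r\otimes1]\le h$ for every $r\in A_+$ with $\sup_{\tau\in T(A)}d_\tau(r)<\delta$.
\end{lemma}

\begin{proof}
By Kirchberg's slice lemma \cite[Lemma 4.1.9]{R3} there are non-zero $y\in\Cu(A)$ and $g\in\Cu(B)$ with $y\otimes g\le h$. Choose $n$ with $[1_B]\le ng$, and use (C4) to find $y_0\ne0$ with $(n+1)y_0\le y$. Choose $\delta>0$ with $d_\tau(y_0)\ge\delta$ for all $\tau\in T(A)$.

Let $r$ be as in the statement, and let $x'\ll[r]$. Let $C$ be the constant given by Lemma \ref{lemma-error} for $x'$, $[r]$ and $y_0$. Choose, in this order, an integer $k$ with $C[1_A]\le ky_0$, a class $g_0\ne0$ with $kg_0\le g$, and an integer $L$ with $[1_B]\le Lg_0$. There is $z$ with $x'\le y_0+z$ and $Lz\le C[1_A]$. Then
\[
z\otimes[1_B]\le Lz\otimes g_0\le ky_0\otimes g_0\le y_0\otimes g,
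\]
and so $x'\otimes[1_B]\le ny_0\otimes g+y_0\otimes g\le h$. Now take the supremum over $x'$.
\end{proof}

\begin{theorem}
\label{thm-main}
Let $A$ and $B$ be simple, unital, infinite dimensional $C^*$-algebras, with $B$ exact. Suppose that $A$ is separable, has stable rank one, and that its quasitraces are traces (for example, that $A$ is exact). Then $A\otimes B$ has strict comparison. If $B$ has a tracial state, then $A\otimes B$ has stable rank one. Otherwise, $A\otimes B$ is purely infinite.
\end{theorem}

\begin{proof}
Quasitraces on exact algebras are traces by \cite{Ha}, and $D=A\otimes B$ is simple by Takesaki's theorem.

Let $y\in\Cu(D)$ be non-zero, and let $a$ be a positive element in a matrix algebra over $D$ with $d_\rho(a)<d_\rho(y)$ for all $\rho\in T(D)$. Fix $\delta>0$, and put $a_0=f_\delta(a)$ and $e=f_{2\delta}(a)$. Every Cuntz class is a supremum of classes from matrix algebras, so strict comparison will follow once we show that $[e]\le y$.

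We first set aside a small part of $y$. By compactness there is $\eta>0$ with $\rho(a_0)+\eta<d_\rho(y)$ for all $\rho$. By (C4) there are non-zero classes $h$ and $h_0$ with $2h_0\ll h\le y$ and $d_\rho(h)\le\eta$ for all $\rho$. By (C2) there is $y_1$ with $2h_0+y_1\le y\le h+y_1$. The class $y_0=y_1+h_0$ is non-zero, and
\[
y_0+h_0\le y,\qquad \rho(a_0)<d_\rho(y_0)\quad(\rho\in T(D)).
\]
By compactness again, there is a non-zero positive contraction $b$ in a matrix algebra over $D$ with $[b]\le y_0$ and $\rho(a_0)<\rho(b)$ for all $\rho$. Choose $n$ such that $a$ and $b$ belong to $A\otimes B_n$, where $B_n=M_n(B)$. Lemma \ref{lemma-quot} gives $e\precsim b$ in $\cM\otimes B_n$.

Let $\e>0$. There is $X\in\ell^\infty(A)\otimes B_n$ such that the image of $e-X^*bX$ in $\cM\otimes B_n$ has norm less than $\e$. Since $B$ is exact, the kernel of the quotient map is $J\otimes B_n$. Using an approximate unit of $J$, we find a positive contraction $s=(s_i)\in J$ and $\theta>0$ such that $r=(s-\theta)_+$ satisfies
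\[
\|(1-r\otimes1)(e-X^*bX)(1-r\otimes1)\|<\e .
\]
Evaluate at a coordinate $i$, and put $Z_i=X_i(1-r_i\otimes1)$. In $A\otimes B_n$ we obtain
\[
e\le2(1-r_i\otimes1)e(1-r_i\otimes1)+2(r_i\otimes1)e(r_i\otimes1)\le2Z_i^*bZ_i+2r_i^2\otimes1+2\e .
\]
Therefore $[(e-3\e)_+]\le[b]+n[r_i\otimes1_B]$. Now $\sup_\tau d_\tau(r_i)\le\theta^{-1}\sup_\tau\tau(s_i)$, which tends to $0$ along $\omega$. By (C4) and Lemma \ref{lemma-small}, we can thus choose $i$ with $n[r_i\otimes1_B]\le h_0$. It follows that $[(e-3\e)_+]\le y_0+h_0\le y$. Since $\e$ was arbitrary, $[e]\le y$, and $D$ has strict comparison.

If $B$ has no tracial state, then neither has $D$, and so $D$ is purely infinite. Otherwise $D$ has a faithful trace and is finite. Thiel has shown that a simple, unital, non-elementary $C^*$-algebra with strict comparison by traces has an almost unperforated and almost divisible Cuntz semigroup \cite[Corollary 2.5]{Th2}. Lin has shown that a finite, simple, unital $C^*$-algebra with such a Cuntz semigroup has stable rank one \cite{Lin}. Hence $D$ has stable rank one.
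\end{proof}

\begin{corollary}
\label{cor-exact}
Let $A$ and $B$ be simple, separable, unital, exact $C^*$-algebras. If $A$ and $B$ have stable rank one, then so has $A\otimes B$. If $A$ is infinite dimensional, it suffices that $A$ has stable rank one and that $B$ is stably finite.
\end{corollary}

\begin{proof}
A stably finite, unital, exact $C^*$-algebra has a tracial state \cite{Ha}. If both factors are infinite dimensional, apply Theorem \ref{thm-main}. In the remaining cases $A\otimes B$ is a matrix algebra over an algebra of stable rank one, and so has stable rank one by \cite{Rf}.
\end{proof}

\begin{corollary}
\label{cor-groups}
Let $G$ be a non-trivial exact discrete group such that $C^*_{\red}(G)$ is simple. Then $C^*_{\red}(G)\otimes A$ has stable rank one and strict comparison for every simple, separable, unital, exact, infinite dimensional $C^*$-algebra $A$ of stable rank one.
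\end{corollary}

\begin{proof}
The algebra $B=C^*_{\red}(G)$ is exact and infinite dimensional, and it has a tracial state.
\end{proof}

\section{Further consequences and remarks}
\label{sec-other}

Let $\mathfrak A$ be the reduced free product of countably many separable, unital, exact $C^*$-algebras with respect to faithful traces, and suppose that the Avitzour condition holds. Then $\mathfrak A$ is simple and has stable rank one (see \cite{DHR}), and it is exact by \cite{Dy}. By Theorem \ref{thm-main}, $\mathfrak A\otimes B$ has stable rank one for every simple, unital, exact $B$ with a tracial state, whatever the stable rank and the trace simplex of $B$ may be.

If the two factors in Theorem \ref{thm-main} each have a unique tracial state, then so has $A\otimes B$. Robert has proved that a simple, unital, infinite dimensional $C^*$-algebra with strict comparison with respect to its unique trace is selfless \cite{Rob}. So $A\otimes B$ is selfless in this case, although neither factor need be.

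Simplicity cannot be dropped from Corollary \ref{cor-exact}, as $C([0,1])\otimes C([0,1])$ shows. Nor is it enough to assume that only one of the factors is exact, even when both have stable rank one; see \cite[Remark 9.7]{Fu2}. In our proof, exactness of $B$ is used once, to identify the kernel of $\ell^\infty(A)\otimes B\to\cM\otimes B$. The assumption on the quasitraces of $A$ enters through Lemma \ref{lemma-error}.

Finally, the method does not reach $C^*_{\red}(G)$ itself. Lemma \ref{lemma-small} trades multiples in one tensor factor against small subdivisions in the other, and this needs two infinite dimensional factors. For strict comparison the restriction is unavoidable, since the algebras of \cite{Vi1} show that Theorem \ref{thm-main} fails for $B=\bC$.

\end{document}
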